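\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\TaQ}{\operatorname{TaQ}}
\newcommand{\Norm}{\operatorname{Norm}}
\newcommand{\re}{\operatorname{re}}
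\newcommand{\im}{\operatorname{im}}
\newcommand{\TC}{\mathsf{TC}^0}
\newcommand{\sref}[1]{\S\ref{#1}}

\begin{document}

\title[The algebraic winding number in closed form]
{The algebraic winding number in closed form: \\
Sturm's theorem and the Fundamental Theorem of Algebra in bounded depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eisermann constructed the winding number of piecewise polynomial loops over any real closed field and computed it by Sturm chains. We show that the chain can be replaced by a formula. It uses only sums, products and signs, its length is polynomial in the degree, and its operations are nested to an absolutely bounded depth. The same formula holds over every real closed field and for all inputs, including multiple roots, common factors and poles at endpoints. From it we derive such formulas for quantifier elimination and for the mapping degree in each fixed dimension. For polynomials with Gaussian integer coefficients we show that all complex roots can be approximated to any precision in uniform $\TC$, and hence in logarithmic space, with no bound on the degree. This complexity class is optimal.
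\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{From algorithms to formulas}

The theorems of Sturm and Cauchy count the roots of a polynomial without finding them. In degree $n$ the count takes up to $n$ euclidean divisions, each of which waits for the previous one. One can instead read the answer from the signs of subresultants \cite{BPR}. These are determinants, and when determinants are written out by the best known methods, the result has length $n^{O(\log n)}$ and a nesting depth that grows with $n$.

We will see that root counting needs neither the divisions nor the determinants. The following definition says what we mean by a formula.

\begin{definition}
A \emph{polynomial expression} is built from variables and rational constants by sums and products, each with any number of operands. A \emph{closed formula} has the form
\[ \Psi(\sign\Delta_1,\dots,\sign\Delta_K), \]
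where the $\Delta_j$ are polynomial expressions, and $\Psi$ is built in the same way but may also use the function $\sign$. The \emph{depth} is the largest number of nested operations. The \emph{size} is the length when everything is written out, with constants in binary and powers as products.

A family of expressions or formulas depending on $n$ is \emph{shallow} if its depth is bounded independently of $n$, its size is $n^{O(1)}$, and it can be written down in time $n^{O(1)}$.
\end{definition}

\subsection{The algebraic winding number}

Throughout, $\R$ is a real closed field and $\C=\R[i]$. For $h\in\R(X)$ and $x\in\R$, let $\Ind_x^+(h)$ and $\Ind_x^-(h)$ be half the sign of $h$ immediately to the right and to the left of $x$ if $x$ is a pole, and zero otherwise. For $a\le b$ the \emph{Cauchy index} is
\begin{equation}\label{eq:index}
\Ind_a^b(h)=\sum_{a\le x<b}\Ind_x^+(h)-\sum_{a<x\le b}\Ind_x^-(h).
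\end{equation}
By convention $\Ind_b^a=-\Ind_a^b$ and $\Ind_a^b(P/0)=0$.

The main theorem of Eisermann \cite[Thm.\,1.2]{Eis} concerns piecewise polynomial loops $\gamma\colon[0,1]\to\C\smallsetminus\{0\}$. It provides a unique integer invariant $w(\gamma)$ that is normalized on rectangles (W1), multiplicative (W2), and homotopy invariant (W3). Its effective content is property (W0): $w(\gamma)$ is half the Cauchy index of $\re\gamma/\im\gamma$, summed over the pieces, and Sturm's algorithm computes it. Our main result strengthens (W0) in the full generality of that theorem.

\begin{theorem}[winding number in closed form]\label{thm:main}
There is a shallow family of closed formulas $I_n$ such that
\[ \Ind_a^b\Bigl(\frac PQ\Bigr)=I_n(a,b,p_0,\dots,p_n,q_0,\dots,q_n) \]
for every real closed field $\R$, all $a,b\in\R$, and all $P=\sum_{j=0}^np_jX^j$ and $Q=\sum_{j=0}^nq_jX^j$ in $\R[X]$. The same holds for $\Ind_{-\infty}^{+\infty}$. Consequently the algebraic winding number has the following property.
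\begin{enumerate}
\item[(W0$^*$)] On loops with at most $n$ pieces of degree at most $n$, the number $w(\gamma)$ is given by a shallow closed formula in the coefficients and the subdivision points.
\end{enumerate}
\end{theorem}

Bounded depth is the best one can ask for. To my knowledge, even a formula of polynomial size and unrestricted depth was not known. The closest result is that of Andrews and Wigderson \cite{AW}, who computed resultants and greatest common divisors in bounded depth. We use their method as a tool. It treats all roots symmetrically, so the work here lies in telling the real roots from the others.

\begin{corollary}[root counting]\label{cor:count}
For nonzero polynomials of degree at most $n$, shallow closed formulas give the number of distinct roots of $P\in\R[X]$ in an interval, and the number of roots of $F\in\C[Z]$, with multiplicity, in a rectangle. Roots at endpoints or in edges have weight $\frac12$, and roots at vertices have weight $\frac14$.
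\end{corollary}

Here is the idea. For a real polynomial $f$ of degree $N$, consider a monomial in its derivatives with even exponents,
\[ U_e=(f')^{2e_1}(f'')^{2e_2}\cdots(f^{(N)})^{2e_N}. \]
Suppose that no derivative vanishes at a root of $f$. At a real root the phase $U_e/\abs{U_e}$ equals $1$. At a nonreal root, however close to the real axis, some derivative makes a definite angle with that axis. Hence the phase averages almost to zero when $e$ runs through a suitable list, which has polynomial length and does not depend on $f$. Finally, the sum of the phases over all roots can be estimated from symmetric functions.

\subsection{Higher dimensions}

Sturm's theorem is the basis of quantifier elimination, and the closed formula can take over this role.

\begin{theorem}[elimination]\label{thm:elim}
Let $\varphi(y,x)$ be a shallow closed formula, where $x$ is one variable and $y$ is a tuple. There are shallow closed formulas in $y$ that give, over every real closed field,
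\begin{enumerate}
\item the truth value of the statement $\exists x\;\varphi(y,x)\ne0$;
\item the sum $\sum_{x\in\R}\varphi(y,x)$, whenever it has only finitely many nonzero terms.
\end{enumerate}
\end{theorem}

The theorem can be applied any fixed number of times. In particular, the closed formula extends from the plane to each fixed dimension.

\begin{corollary}[Kronecker's index]\label{cor:degree}
Fix $m\ge1$. Let $F\colon\R^m\to\R^m$ be a polynomial map of degree at most $n$ without zeros on the boundary of a box $\Gamma$. The mapping degree $\deg(F,\Gamma,0)$ is given by a shallow closed formula in the coefficients of $F$ and the vertices of $\Gamma$.
\end{corollary}

\subsection{Locating the roots in bounded depth}

The effective Fundamental Theorem of Algebra in \cite[Thm.\,1.8]{Eis} gains one binary digit per round of bisection. For integer input, a bounded number of parallel rounds suffices. Recall that uniform $\TC$ consists of the functions computed by DLOGTIME-uniform Boolean circuits with majority gates, of polynomial size and bounded depth. Such functions are computable in logarithmic space.

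\begin{theorem}[Fundamental Theorem of Algebra, bounded depth]\label{thm:FTA}
The following problem is solvable in uniform $\TC$. Given the binary coefficients of $F=c(Z-z_1)\cdots(Z-z_n)\in\ZZ[i][Z]$, of any degree $n\ge1$, and $b\in\NN$ in unary, find $\zeta_1,\dots,\zeta_n\in\QQ(i)$ such that, after renumbering, $\abs{\zeta_j-z_j}\le2^{-b}$ for all $j$.

The Cauchy index and the winding number of rational data are also computable in uniform $\TC$. Root approximation and the Cauchy index are both complete for this class.
\end{theorem}

Neff \cite{Neff} placed root approximation in $\mathsf{NC}$, which allows polylogarithmic depth. Je\v r\'abek \cite{Jer} obtained $\TC$ for each fixed degree and left unbounded degree open. See \sref{sec:history} for related work.

\subsection{Plan of the article}

Section \ref{sec:formulas} collects rules for building closed formulas. Section \ref{sec:real} counts real roots under a genericity hypothesis. Section \ref{sec:index} removes the hypothesis and proves Theorem \ref{thm:main}. Section \ref{sec:elim} treats elimination and higher dimensions, and Section \ref{sec:FTA} proves Theorem \ref{thm:FTA}. Section \ref{sec:history} traces the origin of the tools.

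\section{Closed formulas}\label{sec:formulas}

Consider a construction with a bounded number of stages, each forming polynomially many sums or products of polynomially many earlier results. Writing everything out multiplies the size by a polynomial factor at each stage, so the outcome is shallow. We may therefore reuse intermediate results freely.

\subsection{Working with signs}

If $s=\sign x$, the truth values of $x>0$ and $x=0$ are $\frac12(s^2+s)$ and $1-s^2$. Conjunction is a product, negation is subtraction from $1$, and counting is a sum. Thus the outer part $\Psi$ can distinguish polynomially many cases, or select the first index that satisfies a condition. It can also round: if $\xi$ is at distance less than $\frac12$ from an integer in $[-N,N]$, then that integer is
\begin{equation}\label{eq:round}
\frac12\sum_{j=-N}^{N-1}\sign\bigl(\xi-j-\tfrac12\bigr).
\end{equation}

\subsection{Coefficients and norms}

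\begin{lemma}[coefficients]\label{lem:coeff}
The coefficients of a shallow polynomial expression with respect to one variable are shallow, and so are its derivatives of all orders in that variable.
\end{lemma}

\begin{proof}
The degree is at most the size $s$. By Lagrange interpolation, each coefficient is a linear combination of the values at $0,1,\dots,s$, with rational weights of polynomial length. The derivatives are assembled from the coefficients.
\end{proof}

\begin{lemma}[small parameter]\label{lem:small}
If $\varphi(y,t)$ is a shallow closed formula, then its value for all sufficiently small $t>0$ is given by a shallow closed formula in $y$.
\end{lemma}

\begin{proof}
For small $t>0$, the sign of $\Delta_j(y,t)$ is that of its lowest nonzero coefficient in $t$, or zero if there is none. Apply Lemma \ref{lem:coeff} and select this sign.
\end{proof}

For a monic polynomial $f=(X-z_1)\cdots(X-z_N)$ we write $\Norm_f(H)=H(z_1)\cdots H(z_N)$. Both $f$ and $H$ may depend on further variables.

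\begin{lemma}[Andrews--Wigderson \cite{AW}]\label{lem:norm}
If $f$ and $H$ are shallow polynomial expressions, then so is $\Norm_f(H)$.
\end{lemma}

\begin{proof}
Write $T^Nf(1/T)=1-A(T)$, so that $A(0)=0$. The power sums $\pi_k=\sum_jz_j^k$ satisfy
\[ \sum_{k\ge1}\pi_kT^k\equiv TA'(T)\sum_{l=0}^LA(T)^l \pmod{T^{L+1}}. \]
By Lemma \ref{lem:coeff} they are shallow for $k$ up to any polynomial bound $L$. The sums $\tau_k=\sum_jH(z_j)^k$ for $k\le N$ are linear combinations of power sums, weighted by the coefficients of $H^k$. Finally,
\[ \prod_{j=1}^N\bigl(1+H(z_j)T\bigr)\equiv\sum_{l=0}^N\frac1{l!}\Bigl(\sum_{k=1}^N\frac{(-1)^{k-1}\tau_k}{k}T^k\Bigr)^l\pmod{T^{N+1}}, \]
and the norm is the coefficient of $T^N$.
\end{proof}

\section{Counting real roots by averaging phases}\label{sec:real}

For $f,g\in\R[X]$ with $f\ne0$, the \emph{Tarski query} $\TaQ(g,f)$ is the sum of $\sign g(x)$ over the distinct roots $x\in\R$ of $f$. In this section we compute it for generic $f$ and $g$. We work over $\RR$ and $\CC$ until the last step. All estimates are independent of the size of the coefficients, which is why the result will pass to every real closed field.

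\subsection{Derivatives separate roots}

Thom's lemma says that the signs of the derivatives distinguish the real roots of a real polynomial. We need a quantitative version for complex roots.

\begin{lemma}[separation]\label{lem:Thom}
Let $z\ne z'$ be roots of a polynomial $F\in\CC[Z]$ of degree $N$. For some $k$ with $1\le k<N$ we have
\[ \abs{F^{(k)}(z')-F^{(k)}(z)}>\tfrac13\abs{F^{(k)}(z)}. \]
\end{lemma}

\begin{proof}
Put $s=z'-z$, $a_j=s^jF^{(j)}(z)$ and $a_j'=s^jF^{(j)}(z')$. Choose $m$ such that $2^m\abs{a_m}$ is maximal. Since $a_0=0$ and $a_N\ne0$, we have $1\le m\le N$ and $a_m\ne0$. Taylor's formula gives
\[ a'_{m-1}-a_{m-1}=a_m+\sum_{j=1}^{N-m}\frac{a_{m+j}}{(j+1)!}. \]
As $\abs{a_{m+j}}\le2^{-j}\abs{a_m}$ and $(j+1)!\ge2^j$, the last sum has modulus less than $\frac13\abs{a_m}$. Hence
\[ \abs{a'_{m-1}-a_{m-1}}>\tfrac23\abs{a_m}\ge\tfrac13\abs{a_{m-1}}. \]
This excludes $m=1$, because $a_0=a'_0=0$. Take $k=m-1$.
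\end{proof}

\subsection{A short list of exponents}

\begin{lemma}[cancellation]\label{lem:bias}
For $N\ge2$ one can construct, in time $N^{O(1)}$, a list $\mathcal E$ of vectors $e\in\NN^N$ with entries at most $N^{O(1)}$ that has the following property. If $\omega_1,\dots,\omega_N\in\CC$ have modulus $1$, with $\omega_N=1$ and $\abs{\omega_k-1}\ge\frac13$ for some $k$, then
\begin{equation}\label{eq:bias}
\Bigl|\frac1{\#\mathcal E}\sum_{e\in\mathcal E}\omega_1^{e_1}\cdots\omega_N^{e_N}\Bigr|\le\frac1{8N}.
\end{equation}
\end{lemma}

\begin{proof}
For any list, call the left side of \eqref{eq:bias} its bias $\beta$. We start with the list of length $N^2$ in which each unit vector occurs $N$ times. Its bias satisfies
\[ 1-\beta^2=\frac1{2N^2}\sum_{j,k}\abs{\omega_j-\omega_k}^2\ge\frac1{9N^2},\qquad\text{so}\qquad1-\beta\ge\frac1{18N^2}. \]

We reduce the bias with the graphs of Margulis and Gabber--Galil \cite[Constr.\,8.1, Thm.\,8.2]{HLW}. For every $m$ this is an explicit $8$-regular multigraph on $m^2$ vertices, whose adjacency operator has norm at most $5\sqrt2$ on functions of mean zero.

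Given a list of square length and an integer $r\ge1$, index the list by the vertices of such a graph. Form a new list with one entry for each walk of length $2r$, namely the sum of the vectors at its two ends. The length is multiplied by $64^r$, so it remains a square, and the largest entry at most doubles.

The function $e\mapsto\prod\omega_k^{e_k}$ on the vertices has the form $\mu+\psi$, where $\mu$ is a constant of modulus $\beta$, and $\psi$ has mean zero and mean square modulus $1-\beta^2$. Let $A$ be the operator that averages over walks of length $2r$. The mean over the new list is $\mu^2$ plus the mean of $\psi\cdot A\psi$. By the Cauchy--Schwarz inequality, the new bias satisfies
\[ \beta'\le\beta^2+\lambda(1-\beta^2),\qquad\lambda=(25/32)^r. \]

First take $r=10$, so that $\lambda\le\frac1{10}$. If $\beta\ge\frac14$, then $1-\beta'\ge\frac98(1-\beta)$. If $\beta\le\frac14$, then $\beta'\le\frac14$. After $O(\log N)$ steps we thus have $\beta\le\frac14$ for every admissible $\omega$.

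Next put $B_j=2^{-1-2^j}$, so that $B_0=\frac14$. A step with $\lambda\le B_j^2$ turns the bound $B_j$ into $2B_j^2=B_{j+1}$, and needs only $r=O(2^j)$. We stop as soon as $B_j\le1/(8N)$. The sum of all the $r$ used is $O(\log N)$, so the length and the entries are polynomial in $N$.
\end{proof}

\subsection{Summing phases}\label{sub:phases}

Let $N\ge2$, and let $u_1,\dots,u_N$ be nonzero complex numbers forming a multiset that is invariant under conjugation. We want to estimate $\sum u_j/\abs{u_j}$ from symmetric polynomials. Put
\[ M=1000N^3,\qquad\Lambda=2^{18N},\qquad v_j=u_j^M, \]
and define real numbers $E_k,D_k$ by
\begin{equation}\label{eq:ED}
\prod_{j=1}^N\bigl(1+Tu_j^M(1+Yu_j)\bigr)\equiv\sum_{k=0}^N(E_k+YD_k)T^k\pmod{Y^2}.
\end{equation}
We call an index $k$ \emph{sharp} if
\begin{equation}\label{eq:sharp}
\abs{E_k}^{l-h}>\Lambda^{(k-h)(l-k)}\abs{E_h}^{l-k}\abs{E_l}^{k-h}\qquad\text{whenever }0\le h<k<l\le N.
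\end{equation}
These are the pronounced corners of the Newton diagram. The indices $0$ and $N$ are sharp, and $E_k\ne0$ for every sharp $k$.

For the analysis we number the $u_j$ so that $\abs{u_1}\ge\dots\ge\abs{u_N}$.

\begin{lemma}[gaps]\label{lem:gaps}
Let $0<k<N$ and $\gamma_k=\abs{v_k/v_{k+1}}$.
\begin{enumerate}
\item[(a)] If $\gamma_k\ge2^{16N}$, then
\[ \frac12\le\Bigl|\frac{E_k}{v_1\cdots v_k}\Bigr|\le\frac32\qquad\text{and}\qquad\Bigl|\frac{D_k}{E_k}-(u_1+\dots+u_k)\Bigr|\le\frac{\abs{u_{k+1}}}{200N}. \]
\item[(b)] If $k$ is sharp, then $\gamma_k\ge2^{16N}$.
\item[(c)] If $\gamma_k>2^{21N}$, then $k$ is sharp.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For a set $I$ of $k$ indices put $v_I=\prod_{j\in I}v_j$ and $s_I=\sum_{j\in I}u_j$. Then $E_k=\sum_Iv_I$ and $D_k=\sum_Iv_Is_I$. Let $I_0=\{1,\dots,k\}$. For $I\ne I_0$, let $p$ be the least index in $I_0\smallsetminus I$, and put $q=\abs{u_{k+1}/u_p}$. We have
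\[ \abs{v_I/v_{I_0}}\le q^M\le2^{-16N},\qquad\abs{s_I-s_{I_0}}\le N\abs{u_p}=N\abs{u_{k+1}}/q. \]
There are at most $2^N$ sets $I$, which gives the first estimate. Since $q^{M-1}\le2^{-8N}$, we also get
\[ \Bigl|\frac{D_k}{E_k}-s_{I_0}\Bigr|=\frac{\bigl|\sum_Iv_I(s_I-s_{I_0})\bigr|}{\abs{E_k}}\le2N\,2^{-7N}\abs{u_{k+1}}\le\frac{\abs{u_{k+1}}}{200N}. \]

(b) When $E_k\ne0$, put
\[ \alpha=\min_{h<k}\abs{E_k/E_h}^{1/(k-h)},\qquad\beta=\max_{l>k}\abs{E_l/E_k}^{1/(l-k)}, \]
omitting the terms with $E_h=0$. Both numbers are positive and finite, as $E_0E_N\ne0$. Condition \eqref{eq:sharp} says that $\alpha>\Lambda\beta$.

Suppose this holds, and let $3\beta\le r\le\alpha/3$. On the circle $\abs T=1/r$ we have $\abs{E_jT^j}\le3^{-\abs{j-k}}\abs{E_kT^k}$ for all $j$, so the $k$th term exceeds all the others together. By Rouch\'e's theorem, $\prod(1+v_jT)$ has exactly $k$ zeros inside the circle and none on it. Thus $\abs{v_k}>r>\abs{v_{k+1}}$ for all these $r$, and $\gamma_k>\Lambda/9\ge2^{16N}$.

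(c) For every $j$ we have $\abs{E_j}\le2^N\abs{v_1\cdots v_j}$. Together with (a), this gives $\alpha\ge2^{-N-1}\abs{v_k}$ and $\beta\le2^{N+1}\abs{v_{k+1}}$. Hence $\alpha/\beta\ge2^{-3N}\gamma_k>\Lambda$.
\end{proof}

For consecutive sharp indices $k<l$ we define the real number
\begin{equation}\label{eq:xi}
\xi_{kl}=\Bigl(\frac{D_l}{E_l}-\frac{D_k}{E_k}\Bigr)\Bigl|\frac{E_k}{E_l}\Bigr|^{1/(M(l-k))}.
\end{equation}

\begin{proposition}[phase sum]\label{prop:phase}
We have $\abs{\xi_{kl}}\le2N$. The sum of the $\xi_{kl}$ over all pairs of consecutive sharp indices differs from $\sum_{j=1}^Nu_j/\abs{u_j}$ by at most $\frac1{20}$.
\end{proposition}

\begin{proof}
Put $\rho=\abs{E_l/E_k}^{1/(M(l-k))}$. The estimates of Lemma \ref{lem:gaps}(a) hold at $k$ and at $l$: by (b) at an interior index, and without any error at $0$ and $N$. So $\abs{E_l/E_k}$ is within a factor $3$ of $\abs{v_{k+1}\cdots v_l}$.

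By (c), any two of $\abs{v_{k+1}},\dots,\abs{v_l}$ are within a factor $2^{21N(N-1)}$. Each of them is therefore within a factor $2^{21N^2}$ of $\rho^M$. Since $\abs{2^x-1}\le\abs x$ for $\abs x\le1$, we obtain
\[ \Bigl|\frac{\abs{u_j}}\rho-1\Bigr|\le\frac{21N^2}M\le\frac1{40N}\qquad\text{for }k<j\le l. \]
The second estimate of (a) now yields
\[ \Bigl|\xi_{kl}-\sum_{k<j\le l}\frac{u_j}{\abs{u_j}}\Bigr|\le\frac{2\abs{u_{k+1}}}{200N\rho}+\frac{l-k}{40N}\le\frac{l-k}{20N}. \]
Both assertions follow.
\end{proof}

\subsection{The generic Tarski query}

\begin{theorem}[generic case]\label{thm:generic}
For $2\le N\le n$ there is a shallow closed formula that gives $\TaQ(g,f)$, over every real closed field, whenever $f$ is monic of degree $N$, $\deg g\le n$, and $f$ has no root in $\C$ in common with any of $g,f',\dots,f^{(N)}$.
\end{theorem}

\begin{proof}
Assume first that $\R=\RR$. For $e$ in the list $\mathcal E$ of Lemma \ref{lem:bias}, put
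\[ U_e=g\prod_{k=1}^N\bigl(f^{(k)}\bigr)^{2e_k},\qquad\Phi_e=\sum_{z\in\CC,\ f(z)=0}\frac{U_e(z)}{\abs{U_e(z)}}. \]

\emph{Averaging.} The roots of $f$ are simple. A real root $z$ contributes $\sign g(z)$ to $\Phi_e$. A nonreal root $z$ contributes
\[ \frac{g(z)}{\abs{g(z)}}\,\omega_1^{e_1}\cdots\omega_N^{e_N},\qquad\text{where}\quad\omega_k=\frac{f^{(k)}(z)}{f^{(k)}(\bar z)}. \]
Here $\abs{\omega_k}=1$ and $\omega_N=1$. Lemma \ref{lem:Thom}, applied to $z$ and $\bar z$, gives $\abs{\omega_k-1}>\frac13$ for some $k$. By Lemma \ref{lem:bias},
\begin{equation}\label{eq:average}
\Bigl|\TaQ(g,f)-\frac1{\#\mathcal E}\sum_{e\in\mathcal E}\Phi_e\Bigr|\le\frac18.
\end{equation}

\emph{Passing to signs.} Fix $e$ and apply \sref{sub:phases} to the values of $U_e$ at the roots of $f$. The left side of \eqref{eq:ED} is $\Norm_f\bigl(1+TU_e^M(1+YU_e)\bigr)$. By Lemmas \ref{lem:coeff} and \ref{lem:norm}, all $E_k$ and $D_k$ are shallow polynomial expressions in the coefficients of $f$ and $g$. After squaring, each inequality \eqref{eq:sharp} is a sign condition on a shallow expression. So a shallow closed formula recognizes the pairs of consecutive sharp indices.

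For such a pair, and with $K=20N$, replace $\xi_{kl}$ by
\[ \tilde\xi_{kl}=\frac1{2K}\sum_{j=-2NK}^{2NK}\sign\Bigl(\xi_{kl}-\frac jK\Bigr)=\frac{\lfloor K\xi_{kl}\rfloor+\lceil K\xi_{kl}\rceil}{2K}. \]
The error is at most $1/(40N)$. The divisions and the radical in \eqref{eq:xi} now disappear. Indeed, put $A=D_lE_k-D_kE_l$, $B=E_kE_l$ and $\mu=M(l-k)$. For $r=j/K$, the sign of $\xi_{kl}-r$ is determined by
\[ \sign\xi_{kl}=\sign(AB),\qquad\sign\bigl(\abs{\xi_{kl}}-\abs r\bigr)=\sign\bigl(A^{2\mu}E_k^2-r^{2\mu}B^{2\mu}E_l^2\bigr). \]
Thus the sum $\tilde\Phi_e$ of the $\tilde\xi_{kl}$ over consecutive sharp indices is a shallow closed formula. By Proposition \ref{prop:phase} it differs from $\Phi_e$ by at most $\frac1{20}+\frac1{40}$. By \eqref{eq:average}, the mean of the $\tilde\Phi_e$ differs from $\TaQ(g,f)$ by at most $\frac15$. Rounding as in \eqref{eq:round} gives the exact value.

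\emph{Transfer.} For fixed $N$ and $n$, the correctness of this formula under the stated hypothesis is a first-order sentence in the language of ordered fields. By Tarski's theorem \cite{BCR}, a sentence that holds in $\RR$ holds in every real closed field.
\end{proof}

\begin{example}
Take $f=X^2-c$ with $c\ne0$, and $g=1$. At both roots $(f')^2=4c$, so $\Phi_e=2(\sign c)^{e_1}$. Averaging over even and odd $e_1$ gives $2$ if $c>0$ and $0$ if $c<0$, however small $\abs c$ may be.
\end{example}

\section{The Cauchy index and the winding number}\label{sec:index}

A single deformation deals with multiple roots, common factors and endpoints. It replaces each real root of the denominator by two simple roots, one on either side, and these carry the two halves $\Ind^+$ and $\Ind^-$ of the index.

\subsection{Splitting the poles}

Let $P,Q\in\R[X]$ have degree at most $n$, with $d=\deg Q\ge1$. For $t\in\R$ and $\sigma=\pm1$ put
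\[ f=Q^2-t^{2n+2},\qquad G_\sigma=(tP+\sigma Q)\,Q'. \]

\begin{lemma}[splitting]\label{lem:split}
Let $a,b\in\R$. For all sufficiently small $t>0$, the polynomial $f$ has no root in $\C$ in common with any of $X-a$, $X-b$, $G_{\pm1}$, $f',\dots,f^{(2d)}$. Moreover,
\begin{align}
\Ind_a^b(P/Q)&=\frac18\sum_{\sigma=\pm1}\Bigl[\TaQ\bigl((X-a)G_\sigma,f\bigr)-\TaQ\bigl((X-b)G_\sigma,f\bigr)\Bigr],\label{eq:split}\\
\Ind_{-\infty}^{+\infty}(P/Q)&=\frac14\sum_{\sigma=\pm1}\TaQ(G_\sigma,f).\label{eq:line}
\end{align}
\end{lemma}

\begin{proof}
\emph{Genericity.} The polynomials $X-a$, $X-b$, $Q'$ and $f',\dots,f^{(2d)}$ are nonzero and independent of $t$. For $t\ne0$, a common root of $f$ and $tP+\sigma Q$ is a root of $P^{2n+2}-Q^{2n}$. This polynomial is nonzero as well: otherwise $(n+1)\deg P=nd$, and $n+1$ would divide $d$. So every common root lies in a finite set independent of $t$. Each point of that set is a root of $f$ for at most one $t>0$.

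\emph{Local analysis.} Let $x\in\R$ be a root of $Q$. Near $x$, the function $Q^2$ is strictly decreasing on the left and strictly increasing on the right. Outside fixed neighbourhoods of these roots it has a positive lower bound. For small $t$, the roots of $f$ in $\R$ therefore consist of one pair $y_-<x<y_+$ for each such $x$, and $\sign(QQ')(y_\pm)=\pm1$.

The multiplicity of $x$ is at most $n$, so $\abs{y_\pm-x}^n\le Ct^{n+1}$ for some $C\in\R$ independent of $t$. Hence $\abs{y_\pm-x}/t$ tends to $0$ with $t$. For small $t$ it follows that $\abs{tP/Q}$ is greater than $1$ at $y_\pm$ if $x$ is a pole of $P/Q$, and less than $1$ otherwise. Since $G_\sigma=(tP/Q+\sigma)\,QQ'$, in both cases
\[ \frac14\sum_{\sigma=\pm1}\sign G_\sigma(y_\pm)=\pm\Ind_x^\pm(P/Q). \]

\emph{Summation.} Adding over all roots of $f$ gives \eqref{eq:line}. Let $a<b$. For small $t$, the point $y_+$ lies between $a$ and $b$ exactly when $a\le x<b$, and $y_-$ does so exactly when $a<x\le b$. Inserting the factor $\frac12[\sign(y-a)-\sign(y-b)]$ thus gives \eqref{eq:index}, which proves \eqref{eq:split}. Both sides of \eqref{eq:split} are antisymmetric in $a$ and $b$, so it holds in general.
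\end{proof}

\subsection{The closed formula}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The signs of $q_0,\dots,q_n$ determine $d=\deg Q$, so it suffices to give a formula for each $d$. If $Q$ is constant or zero, the index is $0$.

Let $d\ge1$ and $c=q_d^2>0$. In each query $\TaQ(g,f)$ of Lemma \ref{lem:split}, replace $f$ by the monic polynomial $c^{2d-1}f(X/c)$, and $g$ by $c^{2n}g(X/c)$. This preserves the value of the query and the absence of common roots. Since $\deg g\le2n$, the new coefficients are shallow polynomial expressions in $t$ and the input.

Theorem \ref{thm:generic}, with $2n$ in place of $n$, turns \eqref{eq:split} and \eqref{eq:line} into shallow closed formulas that are correct for all sufficiently small $t>0$. Lemma \ref{lem:small} removes $t$. Adding half the indices of the pieces of a loop gives (W0$^*$).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
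The first count is $\Ind_a^b(P'/P)$. For a rectangle $\Gamma$ with sides parallel to the axes, Perrucci and Roy \cite{PR2} proved that the second count equals
\[ \tfrac12\bigl[w(F|\partial\Gamma)+w(iF|\partial\Gamma)\bigr], \]
where $w(F|\partial\Gamma)$ is half the sum of the Cauchy indices of $\re F/\im F$ along the four positively oriented edges. The restrictions of $\re F$ and $\im F$ to an edge have shallow coefficients by Lemma \ref{lem:coeff}, so Theorem \ref{thm:main} applies.
\end{proof}

\begin{remark}\label{rem:TaQ}
For all $f\ne0$ and all $g$ we have $\TaQ(g,f)=\Ind_{-\infty}^{+\infty}(f'g/f)$. So Tarski queries have shallow closed formulas without any genericity hypothesis.
\end{remark}

\section{Elimination and Kronecker's index}\label{sec:elim}

\subsection{Determining all signs at once}

A Tarski query gives only a sum over the roots. To eliminate a variable we need the signs at the individual roots, and we obtain them from one batch of queries that is fixed in advance.

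\begin{proof}[Proof of Theorem \ref{thm:elim}]
Write $\varphi=\Psi(\sign\Delta_1,\dots,\sign\Delta_K)$, and regard each $\Delta_j(y,X)$ as a polynomial in $X$.

\emph{Sample points.} The number $k$ of those $\Delta_j$ that vanish identically is determined by the signs of their coefficients. We treat each value of $k$ separately. The product $P$ of the remaining $\Delta_j$ is the coefficient of $T^k$ in $\prod_j(\Delta_j+T)$, so it is shallow. Fix an integer $m=n^{O(1)}$ with $2m>\deg P$ for all $y$, and put
\[ f=P\cdot\bigl((1+X^2)P'-2mXP\bigr)\ne0. \]
The roots of $P$ cut $\R$ into open intervals, on each of which $\varphi$ is constant. The function $P/(1+X^2)^m$ tends to $0$ at both ends of each interval, so it has a critical point there. Thus the set $S$ of roots of $f$ in $\R$ contains the roots of $P$ and meets every interval.

It suffices to find a formula for $\sum_{x\in S}\varphi(y,x)$. This is the sum in (2). For (1) we apply the result to $\varphi^2$ and take the sign.

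\emph{Sign vectors.} Let $g_1,\dots,g_J$ be the $2K$ polynomials $\Delta_j\pm t$. For small $t>0$ they do not vanish on $S$, and on $S$ we have
\[ \sign\Delta_j=\tfrac12\bigl[\sign(\Delta_j+t)+\sign(\Delta_j-t)\bigr]. \]
Define $s(x)\in\FF_2^J$ by $\sign g_j(x)=(-1)^{s_j(x)}$. For a linear form $\ell(s)=\sum_{j\in I}s_j$ on $\FF_2^J$, the number
\[ \tau(\ell)=\sum_{x\in S}(-1)^{\ell(s(x))}=\TaQ\Bigl(\prod_{j\in I}g_j,\ f\Bigr) \]
is a shallow closed formula by Remark \ref{rem:TaQ}.

\emph{Hashing.} Fix a power of two $q=n^{O(1)}$ with $q>J(\deg f)^2$ for all $y$. For $\alpha\in\FF_q$ define the $\FF_2$-linear map $H_\alpha(s)=\sum_js_j\alpha^j\in\FF_q$. Two distinct vectors have the same image for at most $J$ values of $\alpha$. Hence some $H_\alpha$ is injective on $s(S)$.

For $\nu\in\FF_q$ and $\varepsilon\in\FF_2$, the number of $x\in S$ with $H_\alpha(s(x))=\nu$ and $s_j(x)=\varepsilon$ is
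\[ c(\alpha,\nu,j,\varepsilon)=\frac1{2q}\sum_\lambda\sum_{\delta\in\FF_2}(-1)^{\lambda(\nu)+\delta\varepsilon}\,\tau(\lambda\circ H_\alpha+\delta s_j), \]
where $\lambda$ runs through the $q$ linear forms $\FF_q\to\FF_2$. This is the orthogonality of characters. All these numbers together involve only polynomially many queries.

The map $H_\alpha$ is injective on $s(S)$ if and only if $c(\alpha,\nu,j,0)\,c(\alpha,\nu,j,1)=0$ for all $\nu$ and $j$. Select the first such $\alpha$. For each $\nu$, the numbers $c$ now tell us how many points of $S$ are mapped to $\nu$, and what their common sign vector is. Evaluate $\Psi$ there, multiply by the number of points, and sum over $\nu$. Finally remove $t$ by Lemma \ref{lem:small}.
\end{proof}

\subsection{The mapping degree}

\begin{proof}[Proof of Corollary \ref{cor:degree}]
Call $y\in\R^m$ regular if $\det F'(x)\ne0$ whenever $F(x)=y$. Over $\RR$, regular values are dense, and each has at most $n^m$ preimages by B\'ezout's theorem. Moreover,
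\[ \delta(y)=\sum_{x\in\Gamma,\ F(x)=y}\sign\det F'(x) \]
takes the same value for all regular $y$ near $0$. For fixed $m$ and $n$ these are first-order statements, so they hold over $\R$. The common value is $\deg(F,\Gamma,0)$.

Applying Theorem \ref{thm:elim}(2) $m$ times gives a shallow closed formula that agrees with $\delta(y)$ at regular values. For an integer $k$ with $\abs k\le n^m$, the degree equals $k$ if and only if
\[ \exists\eta>0\ \ \forall y\ \bigl(y_1^2+\dots+y_m^2<\eta\ \text{and $y$ regular}\ \Rightarrow\ \delta(y)=k\bigr). \]
Including the definition of regularity, this statement has $2m+1$ quantified variables. Eliminate them by Theorem \ref{thm:elim}(1), multiply the truth value by $k$, and sum over $k$.
\end{proof}

\section{The Fundamental Theorem of Algebra in bounded depth}\label{sec:FTA}

We now turn to binary input. Hesse, Allender and Barrington \cite{HAB} proved that division and iterated multiplication of integers lie in uniform $\TC$, and that division is complete for this class. By Kronecker substitution, iterated sums and products of polynomials over $\QQ(i)$, in a fixed number of variables, lie in uniform $\TC$ too. Fractions need not be reduced. The identities in the proof of Lemma \ref{lem:norm} then compute $\Norm_F$ in uniform $\TC$.

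It follows that we can sum a rational function exactly over the roots $z_1,\dots,z_n$ of a monic polynomial $F$. If $\Norm_F(Q)\ne0$, then
\begin{equation}\label{eq:trace}
\sum_{j=1}^n\frac{A(z_j)}{Q(z_j)}=\frac{\text{coefficient of $T$ in }\Norm_F(Q+TA)}{\Norm_F(Q)}.
\end{equation}
In this section a quantity is \emph{polynomial} if it is bounded by a fixed power of the input length, which includes $b$.

\subsection{Giving names to the roots}

Let $F\in\ZZ[i][Z]$ be monic of degree $n\ge2$. Its roots may be exponentially close to each other. We construct a rational function that moves them close to distinct small integers.

\begin{lemma}[names]\label{lem:names}
Given $F$ and a precision $L$ in unary, one can compute in uniform $\TC$ an integer $V$ and a list of fractions $H\in\QQ(i)(Z)$ with the following properties. The integer $V$ is polynomial and independent of $L$. For at least one $H$, the denominator vanishes at no root of $F$, and there is an injection $\nu$ from the set of roots into $\{0,\dots,V\}$ with $\abs{H(z)-\nu(z)}\le2^{-L}$.
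\end{lemma}

\begin{proof}
\emph{Separating tests.} For a root $z$, the number $F^{(k)}(z)$ is an algebraic integer. It has at most $n$ conjugates over $\QQ(i)$, all bounded by $2$ to a polynomial power. If it is nonzero, their product has modulus at least $1$. So for some polynomial $B$, all nonzero values $F^{(k)}(z)$ have modulus in $[2^{-B},2^B]$.

Let $Y_1,\dots,Y_J$ be the polynomials $F^{(k)}/c-1$, where $1\le k<n$ and
\[ c=2^e(c_1+ic_2)\ne0,\qquad e,c_1,c_2\in\ZZ,\quad\abs e\le B+5,\quad\abs{c_1},\abs{c_2}\le32. \]
Consider two distinct roots $z,z'$. By Lemma \ref{lem:Thom}, after exchanging them if necessary, there is a $k$ with $u=F^{(k)}(z)\ne0$ and $\abs{F^{(k)}(z')-u}\ge\abs u/3$. Choose $e$ with $16\le\abs u/2^e<32$, and round $u/2^e$ to a Gaussian integer. This gives a $c$ with $\abs{u/c-1}\le\frac1{16}$. For the corresponding $j$ we have
\begin{equation}\label{eq:tests}
\abs{Y_j(z)}\le\tfrac1{16},\qquad\abs{Y_j(z')}\ge\tfrac13\cdot\tfrac{15}{16}-\tfrac1{16}=\tfrac14.
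\end{equation}

\emph{Approximate bits.} Divide $[\frac1{16},\frac14]$ into $nJ+1$ equal intervals. One of them contains none of the numbers $\abs{Y_j(z)}$ in its interior. Let $r$ be its midpoint. Then $\abs{Y_j(z)}/r$ differs from $1$ by at least $3/(8(nJ+1))$, for all $j$ and all roots $z$. For a suitable $M=O(nJL')$, the fraction
\[ \beta_j=\frac1{1+(Y_j/r)^M} \]
is therefore defined at each root $z$, and is within $2^{-L'}$ of the truth value $s_j(z)$ of $\abs{Y_j(z)}<r$. By \eqref{eq:tests}, distinct roots have distinct vectors $s(z)\in\{0,1\}^J$.

\emph{Hashing.} Choose a prime $p$ with $n^2J<p\le2n^2J$, and put $V=pJ$. For $0\le\alpha<p$, let $\alpha_j\in\{0,\dots,p-1\}$ be the residue of $\alpha^j$. Two distinct roots give the same value of $\nu(z)=\sum_j\alpha_js_j(z)$ modulo $p$ for at most $J$ values of $\alpha$. So $\nu$ is injective for some $\alpha$. With $L'=L+V$, the fraction $H=\sum_j\alpha_j\beta_j$ is as required.

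We list $H$ for all midpoints $r$ and all $\alpha$, written over the denominator $\prod_j(1+(Y_j/r)^M)$. Only iterated sums and products, integer division, and searches over polynomial ranges are used, in a bounded number of stages.
\end{proof}

\subsection{Recovering the roots}

\begin{proof}[Proof of Theorem \ref{thm:FTA}]
The case $n=1$ is division, so let $n\ge2$. Passing to $c^{n-1}F(Z/c)$, we may assume that $F$ is monic. Dividing the results by $c$ afterwards does not increase the errors.

\emph{A test for correctness.} Let $2^B$ bound the moduli of the roots, with $B$ polynomial, and put $\delta=2^{-b}/(2n)$. Choose a polynomial $L_0$ with
\[ 2^{-L_0}\,n\,(2^B+1)^n<\delta^n. \]
Suppose that the coefficients of $\tilde F=(Z-\zeta_1)\cdots(Z-\zeta_n)$ are within $2^{-L_0}$ of those of $F$. On the boundary of the union of the open discs of radius $\delta$ around the roots of $F$, we have $\abs{F-\tilde F}<\delta^n\le\abs F$. By Rouch\'e's theorem, each component contains equally many roots of $F$ and $\tilde F$. Its diameter is at most $2n\delta$, so the $\zeta_j$ solve the problem. This test lies in uniform $\TC$. It remains to produce a list of candidates of which at least one passes.

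\emph{The candidates.} Let $\ell_0,\dots,\ell_V$ be the Lagrange basis polynomials for the nodes $0,\dots,V$. For each $H$ from Lemma \ref{lem:names} whose denominator has nonzero norm, use \eqref{eq:trace} to compute
\[ m_\nu=\sum_{j=1}^n\ell_\nu(H(z_j)),\qquad\sigma_\nu=\sum_{j=1}^nz_j\,\ell_\nu(H(z_j))\qquad(0\le\nu\le V). \]
Round $\re m_\nu$ to an integer $\mu_\nu$. Discard $H$ unless the $\mu_\nu$ are nonnegative with sum $n$. Otherwise form the candidate that contains $\mu_\nu$ copies of $\sigma_\nu/\mu_\nu$ for each $\mu_\nu>0$.

Within distance $1$ of the nodes, all $\abs{\ell_\nu'}$ are bounded by $2^{B'}$, where $B'$ is polynomial and independent of $L$. For the good $H$, the value $\ell_\nu(H(z))$ is thus within $2^{B'-L}$ of $1$ if $\nu(z)=\nu$, and of $0$ otherwise. For large $L$, then, $\mu_\nu$ is the multiplicity of the root named $\nu$, or zero if there is none. In the first case $\sigma_\nu/\mu_\nu$ is within $n2^{B+B'-L}$ of that root. A polynomial $L$ makes this candidate pass the test. We output the first candidate that passes.

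\emph{The Cauchy index.} Let $P,Q\in\QQ[X]$ be nonzero and $a,b\in\QQ$. Distinct roots of $PQ(X-a)(X-b)$ are at least $2^{-L_1}$ apart for some polynomial $L_1$. This follows from the norm argument in Lemma \ref{lem:names}, applied to their differences after scaling them to algebraic integers. Approximate the roots of $P$ and $Q$ to within $2^{-L_1-3}$. We can then decide which roots coincide, which equal their conjugates, and how the real ones are ordered among themselves and relative to $a$ and $b$.

This identifies the real poles of $P/Q$. The sign of $P/Q$ next to a pole is determined by the leading coefficients and by the parity of the number of real roots of $PQ$ further to the right, counted with multiplicity. So \eqref{eq:index} can be evaluated in uniform $\TC$, and with it the winding number.

\emph{Completeness.} Root approximation in degree $1$ contains integer division. For the index, take bits $x_1,\dots,x_n$ with $n$ odd, and put $Q=2\sum_jx_jX^j-n$. Then $Q(0)<0$ and $Q(1)\ne0$. The index $\Ind_0^1(1/Q)$ is $1$ if $Q(1)>0$ and $0$ otherwise, so it is the majority of the bits. Both problems are thus hard for $\TC$ under $\mathsf{AC}^0$ Turing reductions.
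\end{proof}

\subsection{What is left open}

The exponents in our size bounds are large, and the formulas are not meant to compete with Sturm chains in sequential computation. In Corollary \ref{cor:degree}, both the depth and the exponent grow with the dimension. Finally, we have used the existence of complex roots and Tarski's theorem. Our arguments strengthen the computational part of \cite{Eis}, but they do not replace its elementary existence proof.

\section{Historical remarks}\label{sec:history}

\subsection{The algebraic winding number}

The work of Sturm, Cauchy and Liouville is surveyed in \cite{Eis}, from which we have taken the half-integer conventions at endpoints. Perrucci and Roy \cite{PR1} replaced Sturm chains by subresultants in order to bound the degrees in Eisermann's proof. In \cite{PR2} they corrected his auxiliary product formula and extended root counting to vertices. In both papers the index is computed by remainder sequences or subresultants.

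\subsection{Parallel computation}

With Berkowitz' algorithm \cite{Ber}, subresultants give arithmetic circuits of polynomial size for the Cauchy index. Their depth is $O(\log^2n)$ with binary operations, and $O(\log n)$ when long sums are allowed. Ben-Or, Kozen and Reif \cite{BKR} determined the signs of many polynomials at the roots of another in polylogarithmic depth, using Tarski queries of products. General determinants have no shallow expressions, by the theorem of Limaye, Srinivasan and Tavenas \cite{LST}. So general linear algebra cannot lead to Theorem \ref{thm:main}.

Andrews and Wigderson \cite{AW} avoided linear algebra for resultants and greatest common divisors. Andrews, Garg and Schost \cite{AGS} went on to place Hilbert's Nullstellensatz in the counting hierarchy, and on the way they count distinct complex roots in $\TC$. I also recall an announcement by A.~Meiburg that the existential theory of the reals lies in the counting hierarchy. I have not been able to consult it, and its methods may overlap with the statements for binary input in Theorem \ref{thm:FTA}. Theorems \ref{thm:main} and \ref{thm:elim} are of a different kind: their formulas depend on the degree alone, and remain valid when the coefficients are infinitely large or small.

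\subsection{Sources of the tools}

Extracting coefficients by interpolation is a device of Ben-Or; see \cite{AW}. Lemma \ref{lem:Thom} is modelled on the use of Thom's lemma by Coste and Roy \cite{CR}. Lemma \ref{lem:bias} is a version for the circle of the small-bias sets of Naor and Naor \cite{NN}, and its proof is the derandomized squaring of Rozenman and Vadhan \cite{RV}. Reading the moduli of roots from the Newton diagram of their powers is Graeffe's method, as analysed by Ostrowski \cite{Ost}. The first-order term $D_k$ comes from the tangent Graeffe iteration of Malajovich and Zubelli \cite{MZ}. Hashing followed by Fourier inversion, as in \sref{sec:elim}, is a standard technique for sparse Fourier transforms. The step that I believe to be new is the averaging formula \eqref{eq:average}, which makes these tools count real roots exactly.

\end{document}
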